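\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{R})}
\newcommand{\PGL}{\mathrm{PGL}(2,\mathbb{R})}

\begin{document}

\title[Domination and entropy rigidity]{Length Spectrum Domination and Entropy Rigidity for $\Theta$-positive Representations}
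\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $\Theta$-positive representation of a finite-type surface group dominates a Fuchsian representation, when lengths are measured by the functional dual to the $\Theta$-principal $\mathfrak{sl}_2$. For closed surfaces the domination is uniformly strict away from the Fuchsian locus. This covers maximal and Hitchin representations in every rank. We deduce entropy rigidity for all $\Theta$-positive representations of lattices in $\mathrm{PSL}(2,\mathbb{R})$, with no continuity assumption on the limit map in the presence of cusps. The main tool is an extension of Minkowski's determinant inequality to all positive unipotent semigroups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All hyperbolic metrics of finite area on a surface have entropy one. In higher Teichm\"uller spaces the entropy varies, and its maximum is expected to single out the Fuchsian locus. Potrie--Sambarino~\cite{PS} proved this for Hitchin representations of closed surface groups, and Canary--Zhang--Zimmer~\cite{CZZ} allowed cusps. Yao~\cite{Yao} proved it for maximal representations of lattices into $\mathrm{Sp}(2n,\R)$ that have a continuous limit map. He asked for the corresponding result for all $\Theta$-positive representations in the sense of Guichard--Wienhard~\cite{GW}.

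In two cases of rank two, entropy rigidity comes from an inequality that holds curve by curve. Tholozan~\cite{Tho} showed that a Hitchin representation into $\mathrm{PSL}(3,\R)$ has larger length spectrum than some hyperbolic metric. Collier--Tholozan--Toulisse~\cite{CTT} showed the same for maximal representations into $\mathrm{SO}^\circ(2,n)$. The purpose of this paper is to prove this stronger statement for every $\Theta$-positive structure, and to deduce entropy rigidity from it.

\subsection{Length spectrum domination}

Let $G$ be a connected simple Lie group with finite center and a $\Theta$-positive structure. There are four families: split groups, Hermitian groups of tube type, orthogonal groups, and four exceptional groups. Let $\g$ be the Lie algebra, $B$ the Killing form, $\fa$ a Cartan subspace, $\Delta\supset\Theta$ the simple roots, and $\cF_\Theta$ the flag manifold. Write $\kappa$ and $\lambda$ for the Cartan and Jordan projections.

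Define $H\in\fa$ by $\alpha(H)=2$ for $\alpha\in\Theta$ and $\alpha(H)=0$ for $\alpha\in\Delta\setminus\Theta$. The $\Theta$-principal homomorphism $\iota:\PSL\to\mathrm{Ad}(G)$ sends $\mathrm{diag}(e^t,e^{-t})$ to $\exp(tH)$. We measure lengths with the \emph{principal functional}
\[
\phi=\frac{2B(H,\cdot)}{B(H,H)}\in\fa^*.
\]
It is normalized so that $\phi(\lambda(\iota(g)))$ is the translation length of $g$ in the hyperbolic disk $\D$. In the usual coordinates $t_i$ on $\fa$ it is given as follows.
\begin{itemize}
\item Maximal representations into $\mathrm{Sp}(2n,\R)$: $\phi=\frac2n(t_1+\dots+t_n)$. This is the functional $\hat\omega_\alpha$ of \cite{Yao}.
\item Hitchin representations into $\mathrm{PSL}(d,\R)$: $\phi=\frac{6}{d(d^2-1)}\sum_{i=1}^d(d+1-2i)t_i$. For $d=3$ this is the Hilbert length.
\item Positive representations into $\mathrm{SO}^\circ(p+1,p+k)$ with $k>1$:
\[
\phi=\tfrac{6}{p(p+1)(2p+1)}\textstyle\sum_{i=1}^p(p+1-i)t_i.
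\]
\end{itemize}

Let $\Gamma\subset\PSL$ be a lattice. Put $\Lambda_0=\partial\D$ if $\Gamma$ is cocompact. Otherwise let $\Lambda_0$ be the set of parabolic fixed points of $\Gamma$.

\begin{definition}\label{def:pos}
A representation $\rho:\Gamma\to G$ is \emph{$\Theta$-positive} if there is a $\rho$-equivariant map $\xi:\Lambda_0\to\cF_\Theta$ that sends cyclically ordered tuples to positive tuples, and that is continuous if $\Gamma$ is cocompact.

It is \emph{$\Theta$-Fuchsian} if $\mathrm{Ad}\circ\rho$ is conjugate to $\gamma\mapsto\iota(j(\gamma))z(\gamma)$, where $j$ is an isomorphism onto a lattice in $\PSL$ and $z$ takes values in the compact centralizer of $\iota$. Conjugacy and centralizers are taken in the group $\mathrm{Aut}_1(\g)$ of Section~\ref{sec:prelim}.
\end{definition}

When there are cusps, this is more general than the definition in \cite{Yao}, which requires a continuous map on all of $\partial\D$. It includes the positive framed representations of Fock--Goncharov~\cite{FG}. It also includes all representations into tube type groups with maximal Toledo invariant, by \cite[Theorem~8]{BIW}.

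Fix $b_0\in\D$. For $j:\Gamma\to\PSL$, let $\ell_j(\gamma)$ be the translation length of $j(\gamma)$.

\begin{theorem}\label{thm:dom}
Let $\Gamma\subset\PSL$ be a torsion-free lattice and let $\rho:\Gamma\to G$ be $\Theta$-positive.
\begin{enumerate}
\item There are a discrete and faithful $j:\Gamma\to\PSL$ and $A\ge0$ such that, for all $\gamma\in\Gamma$,
\[
\phi(\kappa(\rho(\gamma)))\ge d_\D(b_0,j(\gamma)b_0)-A
\quad\text{and}\quad
\phi(\lambda(\rho(\gamma)))\ge\ell_j(\gamma).
\]
\item If $\Gamma$ is cocompact and $\rho$ is not $\Theta$-Fuchsian, there are a discrete and faithful $j:\Gamma\to\PSL$ and $c>1$ such that, for all $\gamma\in\Gamma$,
\[
\phi(\lambda(\rho(\gamma)))\ge c\,\ell_j(\gamma).
\]
\end{enumerate}
\end{theorem}

Part (2) is false with cusps; see Remark~\ref{rem:cusp}. A maximal representation into a Hermitian group that is not of tube type preserves a maximal tube type subdomain \cite[Theorem~5]{BIW}, and the theorem applies to the action on that subdomain.

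Lower bounds for hyperbolic lengths now transfer to $\rho$ with the same constants. For example, the hyperbolic collar lemma \cite[Theorem~11.6.8]{Bea2} gives the following.

\begin{corollary}
Let $\rho$ be a $\Theta$-positive representation of a closed surface group. If the axes of $\gamma$ and $\eta$ cross, then
\[
\sinh\frac{\phi(\lambda(\rho(\gamma)))}{2}\,\sinh\frac{\phi(\lambda(\rho(\eta)))}{2}\ge1 .
\]
\end{corollary}

\subsection{Entropy rigidity}

For $\psi\in\fa^*$, let $\delta_\rho(\psi)$ be the critical exponent of the series $\sum_{\gamma\in\Gamma}e^{-s\psi(\kappa(\rho(\gamma)))}$.

\begin{theorem}\label{thm:ent}
Let $\Gamma\subset\PSL$ be a lattice and let $\rho:\Gamma\to G$ be $\Theta$-positive. Then $\delta_\rho(\phi)\le1$, with equality if and only if $\rho$ is $\Theta$-Fuchsian.
\end{theorem}

For $G=\mathrm{Sp}(2n,\R)$ and a continuous limit map, this is the main theorem of \cite{Yao}. Combined with a bound from \cite{Yao2}, it gives rigidity for every functional in the interior of the dual Weyl chamber.

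\begin{corollary}\label{cor:all}
In Theorem~\ref{thm:ent}, assume that $\xi$ extends to a continuous positive map on $\partial\D$. Let $\psi=\sum_{\beta\in\Delta}c_\beta\beta$ with all $c_\beta>0$ and $\sum_{\alpha\in\Theta}c_\alpha=1$. Then $\delta_\rho(\psi)\le1$, with equality if and only if $\rho$ is $\Theta$-Fuchsian.
\end{corollary}

\subsection{The symmetric space}

Let $X$ be the symmetric space of $G$, with base point $o$. Scale its metric so that $\iota$ induces an isometric embedding of $\D$. Let $\delta_X(\rho)$ be the critical exponent of $\sum_\gamma e^{-s\,d_X(o,\rho(\gamma)o)}$.

\begin{corollary}\label{cor:sym}
Theorem~\ref{thm:dom} holds with $\phi\circ\kappa$ replaced by displacement in $X$, and $\phi\circ\lambda$ by translation length in $X$. For a $\Theta$-positive representation $\rho$ of any lattice, $\delta_X(\rho)\le1$, with equality if and only if $\rho$ is $\Theta$-Fuchsian.
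\end{corollary}

\begin{proof}
Put $|Z|=2\sqrt{B(Z,Z)/B(H,H)}$ for $Z\in\fa$. Then $d_X(o,go)=|\kappa(g)|$, and the translation length of $g$ is $|\lambda(g)|$. By Cauchy--Schwarz, $|Z|\ge\phi(Z)$, with equality on $\R_{\ge0}H$. Now apply Theorems~\ref{thm:dom} and~\ref{thm:ent}.
\end{proof}

\subsection{A Minkowski inequality}

Let $U_{>0}$ be the positive unipotent semigroup. In Section~\ref{sec:prelim} we associate to $\phi$ a function $F:U_{>0}\to(0,\infty)$.

\begin{theorem}\label{thm:mink}
For all $u,v\in U_{>0}$,
\[
F(uv)\ge F(u)+F(v).
\]
\end{theorem}

For the Hermitian structure of $\mathrm{Sp}(2n,\R)$, the semigroup is the additive cone of positive definite matrices and $F=\det^{1/n}$. In that case the theorem is Minkowski's determinant inequality. For $\mathrm{SL}(d,\R)$, the semigroup consists of the totally positive upper unitriangular matrices. There $F$ is the product of the $d-1$ upper right corner minors, raised to the power $6/(d(d^2-1))$.

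\subsection{Historical comments}

Lee--Zhang~\cite{LZ} conjectured that Hitchin representations dominate Fuchsian ones in the Hilbert length spectrum. Labourie observed that this fails for $d\ge4$; see \cite{Tho}. The conjecture was then weakened, with Fuchsian representations replaced by Hitchin representations into $\mathrm{PSp}(2k,\R)$ or $\mathrm{PSO}(k,k+1)$. Gupta~\cite{Gup} recently proved the weakened conjecture and its analogue for translation lengths in $X$. Theorem~\ref{thm:dom} and Corollary~\ref{cor:sym} show that the original conjecture becomes true for all $d$ if one uses $\phi$, or translation length in $X$, in place of the Hilbert length.

The proofs in \cite{Tho} and \cite{CTT} use affine spheres and maximal surfaces. Mazzoli--Viaggi~\cite{MV} gave another proof for $\mathrm{SO}^\circ(2,n)$ using pleated surfaces. We borrow from them the idea of building hyperbolic structures from a cross ratio and a maximal lamination, and we carry it out with Penner's lambda lengths~\cite{Pen}. Positivity of cross ratios, and a collar lemma comparing roots with weights, were proved for all $\Theta$-positive structures by Beyrer--Guichard--Labourie--Pozzetti--Wienhard~\cite{BGLPW}.

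Entropy rigidity for positive representations into $\mathrm{SO}(p,q)$ was studied by Pozzetti--Sambarino--Wienhard~\cite{PSW}. Kim--Zimmer~\cite{KZ} proved a strict convexity theorem for critical exponents in non-Anosov directions. As noted in \cite{Yao} for $\mathrm{Sp}(2n,\R)$, this gives another route to entropy rigidity when the limit map is continuous. These results concern growth rates and do not give the inequalities of Theorem~\ref{thm:dom}.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} collects the facts about positivity that we use, and defines $F$. In Section~\ref{sec:ptolemy} we prove Theorem~\ref{thm:mink} by a maximum principle. We restate it as a reverse Ptolemy inequality for positive quadruples and find the case of equality. In Section~\ref{sec:models} we show that each ideal triangulation yields a dominated Fuchsian representation. We also show that two of these differ unless the limit set lies on a circle. Section~\ref{sec:proofs} completes the proofs.

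\section{Notation and preliminaries}\label{sec:prelim}

\subsection{The grading}

Let $\mathrm{Aut}_1(\g)$ be the group of automorphisms of $\g$ that act trivially on the restricted Dynkin diagram. Our statements depend only on $\mathrm{Ad}\circ\rho$. So from now on $G=\mathrm{Aut}_1(\g)$, and we write $gZ$ for the action of $g\in G$ on $Z\in\g$. Let $\tau$ be a Cartan involution with $\tau|_\fa=-1$, and let $K$ be its centralizer in $G$. We give $\g$ the inner product $(Z,Z')=-B(Z,\tau Z')$.

Let $\g_k$ be the eigenspace of $\mathrm{ad}\,H$ for the eigenvalue $2k$. Then $\g=\bigoplus_{k\in\mathbb Z}\g_k$, and $B$ pairs $\g_k$ nondegenerately with $\g_{-k}$. Put
\[
\fu=\g_{\ge1},\qquad U=\exp\fu,\qquad U^-=\exp\g_{\le-1}.
\]
Let $L^\circ$ be the connected subgroup with Lie algebra $\g_0$. Taking the component of degree $1$ or $-1$ of the logarithm defines homomorphisms
\[
\pi:U\to\g_1,\qquad \pi^-:U^-\to\g_{-1}.
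\]

The flag manifold $\cF_\Theta$ is the $G$-orbit of the parabolic subalgebra $o^+=\g_{\ge0}$. It also contains $o^-=\g_{\le0}$. For $x\in\cF_\Theta$, let $\fu_x$ be its nilradical. Two flags $x,y$ are \emph{transverse} if $B$ pairs $\fu_x$ and $\fu_y$ nondegenerately. The group $G$ is transitive on transverse pairs, and $\exp\fu_x$ is simply transitive on the flags transverse to $x$.

\subsection{Positivity}

The space $\g_1$ is the sum of $L^\circ$-irreducible pieces $\fu_\alpha$, $\alpha\in\Theta$. A $\Theta$-positive structure provides in each $\fu_\alpha$ an invariant closed convex cone $\fc_\alpha$ with nonempty interior and containing no line. Put $\fc=\bigoplus_\alpha\fc_\alpha$ and $\fc^-=-\tau\fc\subset\g_{-1}$.

Let $U_{\ge0}$ be the semigroup generated by the sets $\exp\fc_\alpha$, and let $U_{>0}$ be its interior in $U$. Define $U^-_{>0}\subset U^-$ in the same way from the cones $-\tau\fc_\alpha$. We use the following results of Guichard--Wienhard~\cite[Theorems~1.4 and~1.6, Sections~5--7 and~13]{GW}.

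\begin{enumerate}
\item[(P1)] $L^\circ$ acts transitively on the interior $\mathring\fc$, and hence on $\mathring\fc^-$.
\item[(P2)] There are $e_0\in\mathring\fc$ and $f_0\in\mathring\fc^-$ with $[e_0,f_0]=H$. The $\mathfrak{sl}_2$-triple $(e_0,H,f_0)$ defines $\iota$, and its centralizer is compact.
\item[(P3)] $U_{>0}U_{\ge0}$ and $U_{\ge0}U_{>0}$ are contained in $U_{>0}$.
\item[(P4)] $U_{>0}\,o^-=U^-_{>0}\,o^+$, and this is a connected component of the set of flags transverse to both $o^+$ and $o^-$.
\end{enumerate}

A tuple of flags is \emph{positive} if it has the form
\[
g\,(o^+,\ u_1\cdots u_m\,o^-,\ \dots,\ u_1u_2\,o^-,\ u_1o^-,\ o^-),\qquad g\in G,\ u_i\in U_{>0}.
\]
Positivity is preserved by dihedral permutations, and the flags of a positive tuple are pairwise transverse \cite[Section~13]{GW}.

The map $\pi^-$ is open, so $\pi^-(U^-_{>0})\subset\mathring\fc^-$. Applying $\tau$ to (P4) gives $U_{>0}^{-1}o^-=(U^-_{>0})^{-1}o^+$. Hence each $y\in U_{>0}$ determines $n(y),n'(y)\in U^-$ with
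\begin{equation}\label{eq:n}
yo^-=n(y)o^+,\quad y^{-1}o^-=n'(y)o^+,\quad \pi^-(n(y))\in\mathring\fc^-,\quad \pi^-(n'(y))\in-\mathring\fc^-.
\end{equation}

\begin{lemma}\label{lem:dual}
$B(W,Y)\ge0$ for all $W\in\fc$ and $Y\in\fc^-$.
\end{lemma}

\begin{proof}
We must show that $(W,W')\ge0$ for $W,W'\in\mathring\fc$. By averaging, choose $W_0\in\mathring\fc$ fixed by $K\cap L^\circ$. By (P1), $W=gW_0$ and $W'=g'W_0$ with $g,g'\in L^\circ$. The group $L^\circ$ is closed under taking adjoints. By its Cartan decomposition, $g'^*g=qk$ with $q$ positive definite and $k\in K\cap L^\circ$. Hence $(W,W')=(qW_0,W_0)>0$.
\end{proof}

\subsection{Circles}

A \emph{circle} is a $G$-translate of
\[
\cC_0=\iota(\PSL)\,o^+=\{o^+\}\cup\exp(\R e_0)\,o^-=\{o^-\}\cup\exp(\R f_0)\,o^+ .
\]
We identify $\cC_0$ equivariantly with $\mathbb{RP}^1$.

\begin{lemma}\label{lem:circle}
Three distinct flags lie on at most one circle. An element of $G$ that preserves $\cC_0$ acts on it projectively. If it also preserves the orientation of $\cC_0$, it is the product of an element of $\iota(\PSL)$ and an element of the centralizer of $\iota$.
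\end{lemma}

\begin{proof}
Let $x,y,z$ be distinct points of a circle $\cC$. By double transitivity we can write $\cC=g\cC_0$ with $x=go^+$, $y=go^-$ and $z=g\exp(te_0)o^-$. Then $E=t\,ge_0$ is the unique element of $\fu_x$ with $\exp(E)y=z$. Since $\cC=\{x\}\cup\exp(\R E)y$, the three points determine $\cC$.

For $\cC=\cC_0$, the elements $E$ obtained in this way span $\mathfrak s=\langle e_0,H,f_0\rangle$. So an element preserving $\cC_0$ normalizes $\mathfrak s$. It induces an element of $\mathrm{Aut}(\mathfrak s)=\PGL$. This element gives its action on $\cC_0$, because $x\in\cC_0$ is determined by the line $\fu_x\cap\mathfrak s$. The remaining claims follow.
\end{proof}

\subsection{The bracket}

Let $d_k=\dim\g_{\ge k}$, and consider the $G$-module $\bigotimes_{k\ge1}\bigwedge^{d_k}\g$. It inherits an inner product from $(\cdot,\cdot)$, and an invariant symmetric bilinear form $\langle\cdot,\cdot\rangle$ from $B$. They satisfy $|\langle\nu,\nu'\rangle|\le\|\nu\|\|\nu'\|$.

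Choose unit vectors
\[
\nu^+\in\bigotimes\nolimits_k\bigwedge\nolimits^{d_k}\g_{\ge k},\qquad
\nu^-\in\bigotimes\nolimits_k\bigwedge\nolimits^{d_k}\g_{\le-k},\qquad \langle\nu^-,\nu^+\rangle=1 .
\]
The line $\R\nu^\pm$ is preserved by the stabilizer of $o^\pm$. The group $U$ fixes $\nu^+$, and $U^-$ fixes $\nu^-$. Put
\[
\chi=\tfrac14B(H,\cdot),\qquad N=\chi(H),
\]
so that $\chi|_\fa=\frac N2\phi$. For $Z\in\g_0$ we have
\[
\sum_{k\ge1}\mathrm{tr}(\mathrm{ad}Z|\g_{\ge k})=\sum_{k\ge1}k\,\mathrm{tr}(\mathrm{ad}Z|\g_k)=\chi(Z),
\]
so $Z\nu^\pm=\pm\chi(Z)\nu^\pm$. Comparing eigenvalues of $H$, we obtain
\begin{equation}\label{eq:chi}
\langle Z\nu^-,\nu^+\rangle=-\chi(Z)\ \ (Z\in\g),\qquad Z\nu^-=-\chi(Z)\nu^-\ \ (Z\in\g_{\le0}).
\end{equation}
The span of $G\nu^+$ is a module with highest weight $\chi|_\fa$. Therefore $g\in G$ acts on it with norm $e^{\chi(\kappa(g))}$.

For $x=go^+$, let $\nu_x$ be a unit vector on the line $\R g\nu^+$. Define
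\[
[x,y]=|\langle\nu_x,\nu_y\rangle|^{1/N},\qquad \sigma(g,x)=\|g\nu_x\|^{1/N}.
\]
The bracket is a continuous symmetric function on $\cF_\Theta\times\cF_\Theta$ with values in $[0,1]$. It is nonzero on transverse pairs. It vanishes on all other pairs, because of the tensor factor $k=1$. Moreover,
\begin{gather}
\sigma(gg',x)=\sigma(g,g'x)\,\sigma(g',x),\qquad \sigma(g,x)\,\sigma(g,y)\,[gx,gy]=[x,y],\label{eq:cocycle}\\
\sigma(g,x)\le e^{\phi(\kappa(g))/2}.\label{eq:norm}
\end{gather}

Finally, define
\[
F(u)=|\langle\nu^-,u\nu^-\rangle|^{1/N}\qquad(u\in U).
\]
Then $F(u^{-1})=F(u)$. By (P4), $F$ is positive on $U_{>0}$ and vanishes on the boundary of $U_{>0}$.

\section{A reverse Ptolemy inequality}\label{sec:ptolemy}

\subsection{Derivatives}

For $n\in U^-$ and $z\in U$, put $\psi_n(z)=|\langle z\nu^-,n\nu^+\rangle|^{1/N}$. Then $\psi_n(1)=1$, and $\psi_n$ is smooth near $1$. For $y\in U_{>0}$, the vector $y\nu^-$ is a multiple of $n(y)\nu^+$, and $y^{-1}\nu^-$ is a multiple of $n'(y)\nu^+$. Hence
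\begin{equation}\label{eq:Fpsi}
F(yz)=F(y)\,\psi_{n'(y)}(z),\qquad F(z^{-1}y)=F(y)\,\psi_{n(y)}(z).
\end{equation}

\begin{lemma}\label{lem:der}
Let $n\in U^-$, $W\in\g_1$ and $Z\in\fu$.
\begin{enumerate}
\item At $s=t=0$, the function $\log\psi_n(\exp(sZ)\exp(tW))$ has derivatives
\[
\partial_s=-\frac{B(nH,Z)}{4N},\qquad
\partial_t=-\frac{B(\pi^-(n),W)}{2N},\qquad
\partial_s\partial_t=\frac{B(nW,Z)}{2N}.
\]
\item If $(e,H,f)$ is an $\mathfrak{sl}_2$-triple and $\pi^-(n)=xf$ with $x\in\R$, then
\[
\psi_n(\exp(te))=1-xt+O(t^3).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $Z'=n^{-1}Z$ and $W'=n^{-1}W$. Since $n$ fixes $\nu^-$,
\[
m(s,t):=\langle\exp(sZ)\exp(tW)\nu^-,n\nu^+\rangle=\langle\exp(sZ')\exp(tW')\nu^-,\nu^+\rangle .
\]
By \eqref{eq:chi}, at the origin we have $\partial_sm=-\chi(Z')=-\frac14B(nH,Z)$. Likewise $\partial_tm=-\chi(W')=-\frac14B(nH,W)$. The component of degree $-1$ of $nH$ is $2\pi^-(n)$. This gives the first two formulas.

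Since $W'-W\in\g_{\le0}$ and $\chi(W)=0$, we have $W'\nu^-=W\nu^--\chi(W')\nu^-$. Hence
\[
\partial_s\partial_t\log m=\langle Z'W'\nu^-,\nu^+\rangle-\chi(Z')\chi(W')=\langle Z'W\nu^-,\nu^+\rangle .
\]
Also $\langle WZ'\nu^-,\nu^+\rangle=0$, because $W\nu^+=0$. So the right-hand side equals
\[
-\chi([Z',W])=\tfrac14B(Z',[H,W])=\tfrac12B(Z,nW).
\]

(2) We have $B(e,f)=\frac12B(H,H)=2N$. So the first derivative of $\log\psi_n(\exp(te))$ at $0$ is $-x$. Let $Y$ be the component of degree $-2$ of $\log n$. The component of degree $-1$ of $ne$ is $[Y,e]-x^2f$, and $B([Y,e],e)=0$. By (1) with $Z=W=e$, the second derivative is $B(ne,e)/2N=-x^2$. These are the first two derivatives of $\log(1-xt)$.
\end{proof}

The next lemma is a case of the positivity of cross ratios \cite[Theorem~A]{BGLPW}. We include a short proof.

\begin{lemma}\label{lem:mono}
For $u,v\in U_{>0}$ we have $F(u)\le F(uv)$ and $F(v)\le F(uv)$.
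\end{lemma}

\begin{proof}
Let $y\in U_{>0}$ and $W\in\fc$. By \eqref{eq:n}, \eqref{eq:Fpsi} and Lemmas~\ref{lem:dual} and~\ref{lem:der}, both $F(y\exp(tW))$ and $F(\exp(tW)y)$ have nonnegative derivative at $t=0$.

Write $v$ as a finite product of elements $\exp(W)$ with $W\in\bigcup_\alpha\fc_\alpha$. This gives a piecewise smooth path from $u$ to $uv$. The path stays in $U_{>0}$ by (P3), so $F$ is nondecreasing along it. The second inequality follows in the same way, by factoring $u$ and multiplying on the left.
\end{proof}

\subsection{The maximum principle}

Fix $w\in U_{>0}$. Consider the open set
\[
\mathcal D=\{u\in U_{>0}\mid u^{-1}w\in U_{>0}\}
\]
and, for $r\ge1$, the function
\[
\Phi_r(u)=F(u)^r+F(u^{-1}w)^r .
\]

The set $\mathcal D$ is relatively compact in $U$. Indeed, if $u\in\mathcal D$ then $\pi(u)$ lies in the compact set $\fc\cap(\pi(w)-\fc)$. Write $u=\prod\exp(W_i)$ with $W_i\in\fc$, so that $\sum W_i=\pi(u)$. Since $\fc$ contains no line, $\sum\|W_i\|\le C\|\pi(u)\|$ for a constant $C$ depending only on $\fc$. So $u$ is bounded.

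Given $u\in\mathcal D$, put
\[
v=u^{-1}w,\qquad n_1=n'(u),\qquad n_2=n(v),\qquad p_1=F(u)^r,\qquad p_2=F(v)^r.
\]
By \eqref{eq:Fpsi},
\begin{equation}\label{eq:Phi}
\Phi_r(uz)=p_1\psi_{n_1}(z)^r+p_2\psi_{n_2}(z)^r .
\end{equation}

\begin{lemma}\label{lem:crit}
Let $u\in\mathcal D$ be a critical point of $\Phi_r$. There are an $L^\circ$-conjugate $(e,H,f)$ of $(e_0,H,f_0)$ and real numbers $x_1<0<x_2$ such that $\pi^-(n_i)=x_if$ for $i=1,2$. Moreover,
\[
\frac{d^2}{dt^2}\Big|_{t=0}\Phi_r(u\exp(te))=r(r-1)(p_1x_1^2+p_2x_2^2).
\]
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:Phi} along all $W\in\g_1$ gives $p_1\pi^-(n_1)+p_2\pi^-(n_2)=0$. By \eqref{eq:n}, the element $f=\pi^-(n_2)$ lies in $\mathring\fc^-$. By (P1), $f=gf_0$ for some $g\in L^\circ$. Take $e=ge_0$, $x_2=1$ and $x_1=-p_2/p_1$. The formula follows from \eqref{eq:Phi} and Lemma~\ref{lem:der}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mink}]
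Let $w=uv$ and $r>1$. By Lemma~\ref{lem:crit}, $\Phi_r$ has no local maximum in $\mathcal D$. So its maximum on $\overline{\mathcal D}$ is attained at a boundary point $u'$.

One of $u'$ and $u'^{-1}w$ lies on the boundary of $U_{>0}$, so one of the two terms of $\Phi_r(u')$ vanishes. The other term is at most $F(w)^r$, by Lemma~\ref{lem:mono} and continuity. Hence
\[
F(u)^r+F(v)^r\le F(uv)^r .
\]
Now let $r\to1$.
\end{proof}

\subsection{The case of equality}

\begin{proposition}\label{prop:eq}
If $u,v\in U_{>0}$ and $F(uv)=F(u)+F(v)$, then the flags $o^+$, $uvo^-$, $uo^-$, $o^-$ lie on a circle.
\end{proposition}

\begin{proof}
Take $w=uv$ and $r=1$. By Theorem~\ref{thm:mink}, $\Phi_1$ attains its maximum on $\mathcal D$ at $u$. We use the notation of Lemma~\ref{lem:crit}.

For $Z\in\fu$, the function $\Phi_1(u\exp(sZ)\exp(te))$ has a maximum at $s=t=0$. Its Hessian there is negative semidefinite, and $\partial_t^2=0$ by Lemma~\ref{lem:crit}. So both $\partial_s$ and $\partial_s\partial_t$ vanish there. The $B$-orthogonal complement of $\fu$ is $\g_{\ge0}$. By \eqref{eq:Phi} and Lemma~\ref{lem:der}, we obtain
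\[
\sum_ip_i\,n_iH\in\g_{\ge0},\qquad \sum_ip_i\,n_i(2e+x_iH)\in\g_{\ge0}.
\]

Write $n_i=m_i\exp(x_if)$ with $m_i\in\exp\g_{\le-2}$. In $\mathfrak{sl}_2$ one has $\exp(xf)H=H+2xf$ and $\exp(xf)(2e+xH)=2e-xH$. So the two conditions become
\begin{equation}\label{eq:two}
\sum_ip_i\,m_i(H+2x_if)\in\g_{\ge0},\qquad \sum_ip_i\,m_i(2e-x_iH)\in\g_{\ge0}.
\end{equation}

We claim that $m_1=m_2=1$. If not, there is $k\ge2$ such that
\[
\log m_i\in Y_i+Y_i'+\g_{\le-k-2},\qquad Y_i\in\g_{-k},\quad Y'_i\in\g_{-k-1},
\]
where $Y_1$ and $Y_2$ are not both zero. Put $Y=\sum p_ix_iY_i$ and $Y'=\sum p_iY_i'$.

Take the components of degrees $-k$ and $-k-1$ of the first sum in \eqref{eq:two}, and the component of degree $-k$ of the second. Since $k\ge2$, terms of order two or more in $\log m_i$ do not contribute to them. We get
\[
\sum_ip_iY_i=0,\qquad (k+1)Y'=[f,Y],\qquad [e,Y']=-kY .
\]
Thus $[e,[f,Y]]=-k(k+1)Y$. In a finite-dimensional representation of $\mathfrak{sl}_2$, the operator $ef$ has no negative eigenvalue. So $Y=0$. Together with $\sum p_iY_i=0$ and $x_1\ne x_2$, this forces $Y_1=Y_2=0$. This contradiction proves the claim.

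Our four flags are the images under $u$ of $o^+$, $n_2o^+$, $o^-$, $n_1o^+$. By the claim, these lie on the circle $\{o^-\}\cup\exp(\R f)o^+$.
\end{proof}

\begin{theorem}\label{thm:ptolemy}
Every positive quadruple $(y_1,y_2,y_3,y_4)$ in $\cF_\Theta$ satisfies
\begin{equation}\label{eq:ptolemy}
[y_1,y_3][y_2,y_4]\ge[y_1,y_2][y_3,y_4]+[y_1,y_4][y_2,y_3].
\end{equation}
If equality holds, the four flags lie on a circle.
\end{theorem}

\begin{proof}
All three products are homogeneous of degree $1/N$ in each vector $\nu_{y_i}$. So we may test the inequality with any nonzero vectors on these four lines. By invariance of $\langle\cdot,\cdot\rangle$, we may take the vectors $\nu^+$, $uv\nu^-$, $u\nu^-$, $\nu^-$ with $u,v\in U_{>0}$. The three products are then $F(uv)$, $F(u)$ and $F(v)$. Apply Theorem~\ref{thm:mink} and Proposition~\ref{prop:eq}.
\end{proof}

\section{Fuchsian models}\label{sec:models}

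In this section $\Gamma$ is a torsion-free lattice, $S=\D/\Gamma$, and $\rho$ is $\Theta$-positive with limit map $\xi$. For $x,y\in\Lambda_0$ and $\gamma\in\Gamma$ we abbreviate
\[
[x,y]=[\xi(x),\xi(y)],\qquad \sigma(\gamma,x)=\sigma(\rho(\gamma),\xi(x)).
\]
Then $[x,y]>0$ for $x\ne y$, and \eqref{eq:ptolemy} holds for cyclically ordered quadruples in $\Lambda_0$.

\subsection{Gluing}

Let $\mathbb A=(\R^2\setminus\{0\})/\pm1$. For $\zeta,\zeta'\in\mathbb A$, let $|\zeta\wedge\zeta'|$ be the absolute value of their determinant. The group $\PSL$ acts simply transitively on the ordered pairs with a given nonzero value of $|\zeta\wedge\zeta'|$. Four elements of $\mathbb A$ whose lines are cyclically ordered satisfy Ptolemy's identity, which is \eqref{eq:ptolemy} with equality.

\begin{definition}
A \emph{model} of a subset $Y\subset\Lambda_0$ is a map $h:Y\to\mathbb A$ with the following two properties.
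\begin{enumerate}
\item The induced map $\bar h:Y\to\mathbb{RP}^1$ is injective and preserves cyclic order.
\item $|h(x)\wedge h(y)|\le[x,y]$ for all $x,y\in Y$.
\end{enumerate}
The model is \emph{tight} on a geodesic $ab$ with $a,b\in Y$ if $|h(a)\wedge h(b)|=[a,b]$.
\end{definition}

The vertex set of an ideal triangle $abc$ has a model that is tight on all three sides, and it is unique up to $\PSL$. Namely, take
\[
h(a)=(1,0),\qquad h(b)=(0,[a,b]),\qquad h(c)=\big(\pm[b,c]/[a,b],\ [a,c]\big),
\]
with the sign fixed by the cyclic order.

\begin{lemma}\label{lem:glue}
Let $Y_1,Y_2\subset\Lambda_0$ lie on opposite sides of a geodesic $ab$, with $Y_1\cap Y_2=\{a,b\}$. Let $h_i$ be a model of $Y_i$ that is tight on $ab$. There is a unique $g\in\PSL$ such that $h_1$ and $gh_2$ agree at $a$ and $b$. Their union $h$ is a model of $Y_1\cup Y_2$.
\end{lemma}

\begin{proof}
Existence and uniqueness of $g$ follow from simple transitivity. The images of $Y_1\setminus\{a,b\}$ and $Y_2\setminus\{a,b\}$ lie in opposite arcs bounded by $\bar h(a)$ and $\bar h(b)$. So $\bar h$ is injective and preserves cyclic order.

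Let $x\in Y_1\setminus\{a,b\}$ and $y\in Y_2\setminus\{a,b\}$. By Ptolemy's identity and Theorem~\ref{thm:ptolemy},
\begin{align*}
|h(x)\wedge h(y)|\,[a,b]&=|h(x)\wedge h(a)|\,|h(y)\wedge h(b)|+|h(x)\wedge h(b)|\,|h(y)\wedge h(a)|\\
&\le[x,a][y,b]+[x,b][y,a]\le[x,y]\,[a,b].\qedhere
\end{align*}
\end{proof}

\subsection{Triangulations}

If $S$ has cusps, a \emph{triangulation} $\cT$ is a geodesic ideal triangulation of $S$, and we put $\cM=\emptyset$.

If $S$ is closed, a \emph{triangulation} $\cT$ consists of a nonempty union $\cM$ of disjoint simple closed geodesics, and a decomposition of $S\setminus\cM$ into finitely many ideal triangles that spiral onto $\cM$. Regard the ends of $S\setminus\cM$ as punctures. Then every topological ideal triangulation of $S\setminus\cM$ can be realized in this way, by Thurston's spinning construction~\cite{Thu}.

The \emph{leaves} of $\cT$ are the lifts to $\D$ of the edges and of the components of $\cM$. Let $\Lambda_\cT\subset\Lambda_0$ be the set of their endpoints. Each point of $\Lambda_\cT$ has a nontrivial stabilizer in $\Gamma$.

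A \emph{region} is a component $\Omega$ of the complement in $\D$ of the lifts of $\cM$. The regions are the vertices of a tree. Each region is tiled by ideal triangles, and the dual graph of this tiling is also a tree. Distinct lifts of $\cM$ have no common endpoint.

Every boundary geodesic $ab$ of $\Omega$ has exactly one endpoint, say $a$, that is a vertex of the tiling of $\Omega$. There are consecutive edges $ax_0,ax_1,\dots$ in $\Omega$ such that $x_m\to b$ monotonically. We call $(x_m)$ a \emph{fan} converging to $b$.

\begin{proposition}\label{prop:model}
For each triangulation $\cT$ there are a model $h$ of $\Lambda_\cT$, tight on every leaf, and a discrete and faithful $j_\cT:\Gamma\to\PSL$ such that
\begin{equation}\label{eq:equiv}
j_\cT(\gamma)h(x)=\sigma(\gamma,x)\,h(\gamma x)\qquad(\gamma\in\Gamma,\ x\in\Lambda_\cT).
\end{equation}
Moreover, there is $A\ge0$ such that, for all $\gamma\in\Gamma$,
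\begin{equation}\label{eq:cartan}
d_\D(b_0,j_\cT(\gamma)b_0)\le\phi(\kappa(\rho(\gamma)))+A .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: one region.} Start with one triangle of a region $\Omega$, and attach the others one at a time using Lemma~\ref{lem:glue}. This gives a model $h$ of the vertex set of $\Omega$ that is tight on all edges. It is unique up to $\PSL$. If $S$ has cusps, the construction of $h$ is complete, and we go to Step~4.

\emph{Step 2: the boundary of a region.} Let $ab$ be a boundary geodesic of $\Omega$, and let $(x_m)$ be a fan converging to $b$. Normalize so that $h(a)=(1,0)$. Then $h(x_m)=[a,x_m](t_m,1)$ for a strictly monotone sequence $(t_m)$, and
\[
|t_m-t_0|=\frac{|h(x_0)\wedge h(x_m)|}{[a,x_0][a,x_m]}\le\frac1{[a,x_0][a,x_m]} .
\]
Since $\xi$ is continuous, $[a,x_m]\to[a,b]>0$. So $t_m$ has a finite limit $t_\infty$. Define
\[
h(b)=\lim h(x_m)=[a,b](t_\infty,1),
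\]
and do this for every boundary geodesic of $\Omega$. The extended map is tight on $ab$. The inequalities $|h(x)\wedge h(y)|\le[x,y]$ pass to the limit.

It remains to check the cyclic order. Let $I_m$ be the open arc between $x_m$ and $a$ that contains $b$. Then $\bar h(b)$ lies in the corresponding open arc between $\bar h(x_m)$ and $\bar h(a)$. Given finitely many points of the extended domain, take $m$ large. The arcs $I_m$ attached to the new points among them are then pairwise disjoint and contain none of the other given points. So $\bar h$ is injective and preserves cyclic order on these points, because it does so on the vertex set.

\emph{Step 3: all regions.} Glue the models of Step~2 along the tree of regions, using Lemma~\ref{lem:glue} again. We obtain a model $h$ of $\Lambda_\cT$. It is tight on every leaf, and $h(x_m)\to h(b)$ for every fan. By the uniqueness at each step, a model with these two properties is unique up to $\PSL$.

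\emph{Step 4: equivariance.} By \eqref{eq:cocycle} and the continuity of $\sigma$, the map $x\mapsto\sigma(\gamma,x)h(\gamma x)$ is a model with the same properties as $h$. Hence it equals $j_\cT(\gamma)h$ for a unique $j_\cT(\gamma)\in\PSL$. The cocycle identity shows that $j_\cT$ is a homomorphism.

Since $\bar h$ preserves cyclic order, the triangles of $\cT$ correspond to ideal triangles with disjoint interiors. The group $\Gamma$ permutes these freely through $j_\cT$. So $j_\cT$ is discrete and faithful.

\emph{Step 5: the estimate.} Fix a leaf $ab$. For $x,y\in\{a,b\}$, \eqref{eq:equiv} and \eqref{eq:norm} give
\[
|h(x)\wedge j_\cT(\gamma)h(y)|\le\sigma(\gamma,y)\,[x,\gamma y]\le e^{\phi(\kappa(\rho(\gamma)))/2}.
\]
Up to sign and the factor $[a,b]$, the four numbers on the left are the entries of $j_\cT(\gamma)$ in the basis $h(a),h(b)$. Since $d_\D(b_0,gb_0)=2\log\|g\|+O(1)$, we obtain \eqref{eq:cartan}.
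\end{proof}

\subsection{Changing the triangulation}

\begin{proposition}\label{prop:two}
Suppose that $S$ has genus at least two and that $\xi(\Lambda_0)$ is not contained in a circle. Then there are triangulations $\cT$ and $\cT'$ such that $j_\cT$ and $j_{\cT'}$ are not conjugate in $\PGL$.
\end{proposition}

\begin{proof}
Call a triangulation \emph{good} if $S\setminus\cM$ is connected and no triangle has two of its sides identified. Good triangulations exist when $S$ has cusps. When $S$ is closed, they exist with $\cM$ any nonseparating simple closed geodesic. In both cases $S\setminus\cM$ has positive genus. So we can start from a triangulation with one vertex, and add each further puncture by subdividing a triangle into three. Every triangulation has $-2\chi(S)\ge4$ triangles, where $\chi(S)$ is the Euler characteristic.

\emph{Step 1: a strict inequality.} We claim that some good $\cT$ has adjacent triangles $abc$ and $acd$ in $\D$ with
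\begin{equation}\label{eq:strict}
[a,c][b,d]>[a,b][c,d]+[a,d][b,c].
\end{equation}

Suppose not, and let $\Omega$ be a region of a good triangulation. By Theorem~\ref{thm:ptolemy}, $\xi$ maps the vertices of any two adjacent triangles of $\Omega$ into a circle. By Lemma~\ref{lem:circle} and the connectedness of the dual tree, $\xi$ maps all vertices of $\Omega$ into a single circle $\cC_\Omega$. This circle is invariant under the image by $\rho$ of the stabilizer of $\Omega$. If $S$ has cusps, the vertex set is $\Lambda_0$, and we have a contradiction.

If $S$ is closed, let $a_1,b_1,a_2,b_2,\dots$ be standard generators of $\Gamma$. For $i=1,2$, take a good triangulation in which $\cM$ is the geodesic of $a_i$. The subgroup $\Gamma_i$ generated by all the generators except $b_i$ stabilizes a region $\Omega_i$. The set $\xi^{-1}(\cC_{\Omega_i})$ is closed, nonempty and $\Gamma_i$-invariant. So it contains the limit set of $\langle a_1,a_2\rangle$, which is infinite.

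By Lemma~\ref{lem:circle}, $\cC_{\Omega_1}=\cC_{\Omega_2}$. The preimage of this circle is invariant under $\langle\Gamma_1,\Gamma_2\rangle=\Gamma$, so it is all of $\partial\D$. This contradiction proves the claim.

\emph{Step 2: a flip.} Take $\cT$ and $Q=abcd$ as in \eqref{eq:strict}. Since $\cT$ is good, the two triangles of $Q$ lie in different $\Gamma$-orbits. So we may replace the diagonal $ac$ by $bd$ in every translate of $Q$. This gives a triangulation $\cT'$ with $\Lambda_{\cT'}=\Lambda_\cT$, and the four sides of $Q$ are leaves of both.

The surface $S\setminus\cM$ is connected and has more than two triangles. So some side of $Q$ borders a triangle $T$ that belongs to both triangulations. Let $h$ and $h'$ be the models of $\cT$ and $\cT'$ given by Proposition~\ref{prop:model}.

Suppose that $j_{\cT'}=gj_\cT g^{-1}$, where $g$ is a matrix with $|\det g|=1$. Let $x\in\Lambda_\cT$, and choose $\gamma\neq1$ fixing $x$. By \eqref{eq:equiv}, both $h'(x)$ and $gh(x)$ are eigenvectors of $j_{\cT'}(\gamma)$ for an eigenvalue of modulus $\sigma(\gamma,x)$. A nontrivial element of $\PSL$ has at most one eigenline for each modulus. Hence $h'(x)=r(x)\,gh(x)$ for some $r(x)>0$.

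Tightness gives $r(x)r(y)=1$ for every common leaf $xy$. The three sides of $T$ force $r=1$ at the vertices of $T$. The sides of $Q$ then force $r=1$ at $a,b,c,d$. By Ptolemy's identity for $h$,
\[
[b,d]=|h'(b)\wedge h'(d)|=|h(b)\wedge h(d)|=\frac{[a,b][c,d]+[a,d][b,c]}{[a,c]} .
\]
This contradicts \eqref{eq:strict}.
\end{proof}

\section{Proofs of Theorems \ref{thm:dom} and \ref{thm:ent}}\label{sec:proofs}

For $j:\Gamma\to\PSL$, let $\delta(j)$ be the critical exponent of $\sum_\gamma e^{-s\,d_\D(b_0,j(\gamma)b_0)}$. We use three known facts about Fuchsian representations.

\begin{enumerate}
\item[(F1)] If $\Gamma$ is finitely generated and $j$ is discrete and faithful, then $\delta(j)\le1$. Equality holds if and only if $j(\Gamma)$ is a lattice (Beardon~\cite{Bea1}, Patterson~\cite{Pat}).
\item[(F2)] Let $j_0,j_1$ be isomorphisms of $\Gamma$ onto lattices, not conjugate in $\PGL$. Then
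\[
\sum_\gamma\exp\Big(-\frac s2\big(d_\D(b_0,j_0(\gamma)b_0)+d_\D(b_0,j_1(\gamma)b_0)\big)\Big)<\infty
\]
for some $s<1$ (Bishop--Steger~\cite{BS}).
\item[(F3)] If moreover $\Gamma$ is a closed surface group, there are a discrete and faithful $j$ and $c>1$ with $\frac12(\ell_{j_0}+\ell_{j_1})\ge c\,\ell_j$.
\end{enumerate}

Fact (F3) is the case of $\mathrm{SO}^\circ(2,2)$ in \cite[Theorem~4]{CTT}. It also follows from Weil--Petersson convexity. Join the two hyperbolic structures by a Weil--Petersson geodesic parametrized by $[-1,1]$ \cite{Wol}. Wolf's formula \cite[Theorem~1.1]{Wolf} bounds the second derivative of the length of $\gamma$ from below by the integral over $\gamma$ of a positive continuous function that does not depend on $\gamma$. So $\ell''\ge\epsilon^2\ell$ for some $\epsilon>0$ and all $\gamma$. The midpoint then satisfies (F3) with $c=\cosh\epsilon$.

\begin{lemma}\label{lem:fuchs}
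Let $\rho$ be a $\Theta$-positive representation of a lattice $\Gamma$, and suppose that $\xi(\Lambda_0)$ lies in a circle. Then, after conjugation, $\rho(\gamma)=\iota(j(\gamma))z(\gamma)$, where $j:\Gamma\to\PSL$ is faithful and $z$ takes values in the centralizer of $\iota$. Moreover, $\delta(j)=\delta_\rho(\phi)$.
\end{lemma}

\begin{proof}
We may assume that the circle is $\cC_0$. It is $\rho(\Gamma)$-invariant by Lemma~\ref{lem:circle}.

Comparing eigenvalues of $H$ shows that $F(\exp(te_0))$ is a constant multiple of $|t|$. So on $\cC_0=\mathbb{RP}^1$ the three products in \eqref{eq:ptolemy} are proportional to the corresponding products of determinants. Hence \eqref{eq:ptolemy} holds for four distinct points of $\cC_0$ only if the first and third separate the second and fourth. Therefore the injective map $\xi$ preserves or reverses cyclic order. It follows that $\rho(\Gamma)$ preserves the orientation of $\cC_0$.

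Lemma~\ref{lem:circle} now gives the decomposition. The homomorphism $j$ is faithful because $\xi$ is injective and equivariant. Since the centralizer is compact,
\begin{equation}\label{eq:fuchs}
\kappa(\rho(\gamma))=\tfrac12d_\D(b_0,j(\gamma)b_0)\,H+O(1),
\end{equation}
and this gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dom}]
For (1), take $j=j_\cT$ for any triangulation $\cT$. The first inequality is \eqref{eq:cartan}. For the second, apply \eqref{eq:cartan} to $\gamma^m$, divide by $m$, and let $m\to\infty$.

For (2), suppose first that $\xi(\partial\D)$ lies in a circle, and let $j$ be given by Lemma~\ref{lem:fuchs}. By (1) and (F1), $\delta(j)=\delta_\rho(\phi)$ is finite, so $j$ is discrete. A discrete and faithful representation of a closed surface group is cocompact. So $\rho$ is $\Theta$-Fuchsian, contrary to the hypothesis.

Hence Proposition~\ref{prop:two} applies. It gives $j_0$ and $j_1$, not conjugate in $\PGL$, that both satisfy (1). By (F3), for all $\gamma$,
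\[
\phi(\lambda(\rho(\gamma)))\ge\tfrac12\big(\ell_{j_0}(\gamma)+\ell_{j_1}(\gamma)\big)\ge c\,\ell_j(\gamma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ent}]
Choose a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index such that $\D/\Gamma'$ has genus at least two. Passing to $\Gamma'$ changes neither $\Lambda_0$ nor $\delta_\rho(\phi)$. For each triangulation $\cT$ of $\D/\Gamma'$, \eqref{eq:cartan} and (F1) give
\[
\delta_\rho(\phi)\le\delta(j_\cT)\le1 .
\]
If $\rho$ is $\Theta$-Fuchsian, then \eqref{eq:fuchs} holds and $\delta_\rho(\phi)=1$.

Conversely, suppose that $\delta_\rho(\phi)=1$. Then $\delta(j_\cT)=1$ for every $\cT$, so every $j_\cT(\Gamma')$ is a lattice. Suppose that $\xi(\Lambda_0)$ is not contained in a circle. Take the two representations given by Proposition~\ref{prop:two}, and average the corresponding inequalities \eqref{eq:cartan}. By (F2) we get $\delta_\rho(\phi)<1$, a contradiction.

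So Lemma~\ref{lem:fuchs} applies to $\Gamma$. It gives a faithful $j$ with $\delta(j)=1$. This $j$ is discrete because $\delta(j)$ is finite, and $j(\Gamma)$ is a lattice by (F1). Hence $\rho$ is $\Theta$-Fuchsian.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
By H\"older's inequality, $1/\delta_\rho$ is concave on the cone of functionals that are nonnegative on the Weyl chamber. Yao~\cite[Theorem~1.2]{Yao2} proved that $\delta_\rho(\alpha)\le1$ for $\alpha\in\Theta$ when the limit map is continuous on $\partial\D$. Hence $\delta_\rho(\psi')\le1$ for every nonnegative combination $\psi'$ of simple roots with $\psi'(H)=2$.

We have $\psi(H)=\phi(H)=2$, and all coefficients of $\psi$ are positive. So for small $\epsilon>0$ we can write $\psi=\epsilon\phi+(1-\epsilon)\psi'$ with such a $\psi'$. Therefore
\[
\frac1{\delta_\rho(\psi)}\ge\frac{\epsilon}{\delta_\rho(\phi)}+1-\epsilon\ge1 .
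\]
Equality forces $\delta_\rho(\phi)=1$, and then $\rho$ is $\Theta$-Fuchsian by Theorem~\ref{thm:ent}. The converse follows from \eqref{eq:fuchs}.
\end{proof}

\begin{remark}\label{rem:cusp}
Theorem~\ref{thm:dom}(2) does not extend to surfaces with cusps. Let $j_0$ and $j_1$ be the holonomies of two distinct points in the Teichm\"uller space of a cusped surface, lifted to $\mathrm{SL}(2,\R)$. Then $\rho=j_0\oplus j_1:\Gamma\to\mathrm{Sp}(4,\R)$ is maximal and not $\Theta$-Fuchsian, and $\phi\circ\lambda\circ\rho=\frac12(\ell_{j_0}+\ell_{j_1})$.

Let $\eta\in\Gamma$ be parabolic, and let $\gamma\in\Gamma$ not commute with $\eta$. If $j$ is discrete, faithful and dominated by $\rho$, then $j(\eta)$ is parabolic. So both $\phi(\lambda(\rho(\gamma\eta^m)))$ and $\ell_j(\gamma\eta^m)$ equal $2\log m+O(1)$. Hence no constant $c>1$ is possible.
\end{remark}

\end{document}
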